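\documentclass[11pt,fleqn,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}

\begin{document}

\begin{center}\Large\bf
Bessel behavior for the average characteristic polynomial of a lattice Dirac operator at the origin of the spectrum
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Averages of characteristic polynomials of invariant random matrices are described at the origin of the spectrum by Bessel functions. The same functions are predicted for the Dirac operator of a gauge theory with broken chiral symmetry. We prove this prediction, the Leutwyler--Smilga formula, for $U(1)$ lattice gauge theory at infinite coupling with one staggered fermion, in every dimension $d\geq3$. The volume is the only large parameter. The main step is to show that the dimer model on $\Z^d$ has a unique measure of maximal entropy. We also show that its monomer correlations have a thermodynamic limit, and that the two-point function tends to the square of the chiral condensate. The proofs combine an infrared bound, the swapping of infinite alternating paths, and unique factorization of generating polynomials.
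\end{abstract}

\section{Introduction}

Random matrices enter quantum chromodynamics through a conjecture of Shuryak and Verbaarschot \cite{SV}. When chiral symmetry is spontaneously broken, the smallest eigenvalues of the Dirac operator should behave like those of a large random matrix. The conjecture grew out of a formula of Leutwyler and Smilga \cite{LS}. For one flavor of mass $m$, in a volume $n$ and in a sector of index $\nu$, this formula states that the averaged fermion determinant is proportional to $I_\nu(\Sigma nm)$ when $m$ is of order $1/n$. Here $I_\nu$ is the modified Bessel function and $\Sigma$ is the chiral condensate.

The random matrix side of this correspondence is well understood. Consider $n\times n$ Hermitian matrices with density proportional to $|\det H|^{2\alpha}e^{-n\,{\rm tr}\,V(H)}$, and suppose that the limiting eigenvalue density $\psi$ is positive at $0$. Following \cite{ADMN,AF,SF}, Vanlessen \cite{V} proved that averages of products and ratios of characteristic polynomials are governed near the origin by Bessel kernels that do not depend on $V$. The simplest case, for even $V$ and even $n$, is
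\begin{equation}\label{rmt}
\frac{\E\det\bigl(\frac{\zeta}{\pi\psi(0)n}-H\bigr)}{\E\det(-H)}\longrightarrow
\Gamma(\nu+1)\Bigl(\frac\zeta2\Bigr)^{-\nu}J_\nu(\zeta),\qquad \nu=\alpha-\tfrac12 .
\end{equation}
Such ensembles have no spatial structure. Results for sparser models, such as band matrices \cite{Shch} or the bulk of random regular graphs \cite{BH}, still let the number of nonzero entries per row tend to infinity. A lattice Dirac operator has a bounded number of them.

\medskip

Our aim is to prove the Bessel law for such an operator. Throughout the paper, $d\geq3$ is fixed, $L\geq4$ is even, $\T=\T_L=(\Z/L\Z)^d$ and $n=L^d$. A site $x$ is called even or odd according to the sign $\eps(x)=(-1)^{x_1+\dots+x_d}$. Let $H=(H_{xy})_{x,y\in\T}$ be Hermitian, with $H_{xy}=0$ unless $x$ and $y$ are neighbors. We assume that the entries on different edges are independent, and that
\[
\E H_{xy}=0,\qquad \E|H_{xy}|^2=1 .
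\]
If the entries are uniform on the unit circle, then $iH$ is, up to normalization, the staggered Dirac operator of $U(1)$ lattice gauge theory at infinite coupling. For an integer $\nu\geq0$, let $H^{(\nu)}$ be obtained from $H$ by deleting a set of $\nu$ even sites, chosen uniformly and independently of $H$. This forces $\nu$ zero modes.

In the expansion of $\E\det(z-H)$ only products of disjoint transpositions survive \cite{GG,RW}. Thus
\begin{equation}\label{matching}
\E\det(z-H)=\sum_M(-1)^{|M|}z^{n-2|M|},
\end{equation}
where $M$ runs over the matchings of $\T$, that is, the sets of pairwise disjoint edges, called dimers. For a finite set of sites $X$ and $m\geq0$ put
\[
Z_m(X)=\sum_M m^{|X|-2|M|},
\]
the sum being over the matchings of the graph induced on $X$. In particular $Z_0(X)$ counts perfect matchings, and $Z_m(\T)=\E\det(m+iH)$. Let $\PP_{L,m}$ be the probability measure on matchings of $\T$ with weights $m^{n-2|M|}/Z_m(\T)$.

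Heilmann and Lieb \cite{HL} showed that this model has no phase transition at $m>0$. The scale $m\sim1/n$ probes the point $m=0$, which their theory leaves out. There, long-range order was obtained by reflection positivity, by Salmhofer and Seiler \cite{SS} for $d\geq4$ and by Taggi \cite{Taggi} for $d\geq3$. These are lower bounds, and they do not give the existence of limits. For $d=2$ the dimer model is solvable and has a unique measure of maximal entropy \cite{BP,Sheffield}. For $d=3$, Chandgotia, Sheffield and Wolfram \cite{CSW} proved that the entropy is strictly concave in the interior of the set of mean currents, and asked whether the corresponding Gibbs measures are unique. To our knowledge this has remained open even at zero current. See \cite{HKMS} for the physical predictions.

\medskip

We prove three theorems.

\begin{theorem}\label{thm:bessel}
There is a constant $\Sigma>0$, depending only on $d$, such that for every integer $\nu\geq0$
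\begin{equation}\label{main}
\lim_{L\to\infty}\frac{\E\det\bigl(\frac{\zeta}{\Sigma n}-H^{(\nu)}\bigr)}{\E\det(-H)}=(-\Sigma)^\nu J_\nu(\zeta),
\end{equation}
uniformly for $\zeta$ in compact subsets of $\mathbb C$. In particular,
\[
\lim_{L\to\infty}\frac{\E\det(t/n+iH)}{\E\det(iH)}=I_0(\Sigma t).
\]
\end{theorem}

\begin{theorem}\label{thm:unique}
Among the translation invariant probability measures on perfect matchings of $\Z^d$, exactly one has maximal entropy. This measure $\mu$ is mixing. The measures $\PP_{L,m}$ converge locally to $\mu$ whenever $L\to\infty$ and $m\to0$, with no condition relating the two. This includes the uniform measures on perfect matchings of $\T_L$.
\end{theorem}

\begin{theorem}\label{thm:monomer}
Let $D\subset\Z^d$ be finite, with equally many even and odd sites. Then the limit
\[
\mathcal C(D)=\lim_{L\to\infty,\ m\to0}\frac{Z_m(\T_L\setminus D)}{Z_m(\T_L)}
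\]
exists, again with no condition relating $L$ and $m\geq0$. The constant of Theorem \ref{thm:bessel} satisfies
\begin{equation}\label{Sigma}
\Sigma^2=\lim_{x\to\infty,\ x\ {\rm odd}}\mathcal C(\{0,x\}),\qquad
\Sigma=\lim_{m\to0,\ mn\to\infty}\frac1n\,\partial_m\log Z_m(\T_L).
\end{equation}
\end{theorem}

\begin{remark}
The second formula in \eqref{Sigma} identifies $\Sigma$ as the chiral condensate. It takes the place of $\pi\psi(0)$ in \eqref{rmt}. By Hurwitz's theorem, the $k$-th positive zero of the matching polynomial \eqref{matching} is asymptotic to $j_{0,k}/(\Sigma n)$, where $j_{0,k}$ is the $k$-th positive zero of $J_0$.

In the gauge theory, write $\pm\lambda_1,\dots,\pm\lambda_{n/2}$ for the eigenvalues of $H$, and let $\E_1$ be the expectation with one massless dynamical fermion, that is, with weight $|\det H|$. Comparing Taylor coefficients gives the Leutwyler--Smilga sum rules
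\[
\lim_{L\to\infty}\frac1{(\Sigma n)^{2k}}\,\E_1\sum_{j_1<\dots<j_k}\frac1{\lambda_{j_1}^2\cdots\lambda_{j_k}^2}=\frac1{4^k(k!)^2},\qquad k\geq1 .
\]
\end{remark}

\begin{remark}
Our results concern a single characteristic polynomial, at infinite coupling. We do not obtain averages of products or ratios, nor the limiting eigenvalue process.
\end{remark}

The function $m\mapsto Z_m(\T)$ satisfies an exact differential equation. It becomes Bessel's equation if the spatial average of the monomer two-point function is asymptotically constant near $m=0$. So we have to exclude a change of phase between $m=0$ and $1/n\ll m\ll1$.

We first use the second regime to construct one measure of maximal entropy. When it is superimposed on any other such measure, distant sites are unlikely to lie on the same alternating path. We then exchange the two matchings along a random collection of paths. This preserves entropy, so that the new matchings are independent after a suitable conditioning. Unique factorization shows that their conditional laws are the old ones, up to order, and this forces the two measures to agree.

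Several ingredients come from earlier work. Reflection positivity \cite{FSS,FILS} was applied to this model in \cite{SS}, and we sharpen the infrared bound found there. Swapping infinite paths at no cost in entropy is an idea of \cite{Sheffield,CSW}. Lemma \ref{lem:hall} is related to the patching theorem of \cite{CSW}, which also rests on Hall's theorem. The use of an infrared bound to control connections between two copies of a system is in the spirit of \cite{ADS}.

\medskip

Section \ref{sec:md} contains the estimates on the torus. In Section \ref{sec:paths} we study the paths formed by two independent matchings. The theorems are proved in Section \ref{sec:proofs}. The letters $C$ and $c$ denote positive constants whose values may change.

\section{The corresponding monomer-dimer problem}\label{sec:md}

We work in the commutative complex algebra generated by variables $\sigma_x$, $x\in\T$, with $\sigma_x^2=0$. Write $\sigma_D=\prod_{x\in D}\sigma_x$, let $[F]$ be the coefficient of $\sigma_\T$ in $F$, and define
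\[
\langle F\rangle=\frac1{Z_m(\T)}\Bigl[F\,e^{m\sum_x\sigma_x}\prod_{xy}(1+\sigma_x\sigma_y)\Bigr].
\]
Products and sums indexed by $xy$ run over edges. Then $\langle\sigma_D\rangle=Z_m(\T\setminus D)/Z_m(\T)$. This is the total mass of the measure $\PP^D$ that gives weight $m^{n-|D|-2|M|}/Z_m(\T)$ to each matching $M$ of $\T\setminus D$. We use the notation
\[
s=\langle\sigma_0\rangle=\frac1n\partial_m\log Z_m(\T),\qquad G(x)=\langle\sigma_0\sigma_x\rangle,\qquad \overline G=\frac2n\sum_{x\ {\rm odd}}G(x).
\]
The number $p=G(e_1)$ is the probability that a given edge is a dimer. So $p\leq1/(2d)$, with equality if $m=0$.

Let $\theta$ be a reflection of $\T$ in a pair of hyperplanes through midpoints of edges, exchanging two halves $\T_+$ and $\T_-$. Extend it to a conjugate-linear automorphism of the algebra. If $F$ and $F'$ involve only variables from $\T_+$, then
\begin{equation}\label{factor}
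[F\,\theta F']=[F]_+\,\overline{[F']_+},
\end{equation}
where $[\,\cdot\,]_+$ is the coefficient of $\sigma_{\T_+}$. Expanding the factors $1+\sigma_x\theta\sigma_x$ of the edges between the two halves, we see that $\langle F\theta F'\rangle$ is a positive semidefinite Hermitian form. Hence
\begin{equation}\label{RP}
|\langle F\theta F'\rangle|^2\leq\langle F\theta F\rangle\langle F'\theta F'\rangle .
\end{equation}

We will use the following standard principle. For a configuration $a=(a_x)_{x\in\T}$, let $a^\pm$ be the $\theta$-symmetric configuration that agrees with $a$ on $\T_\pm$. Suppose that a function $\Phi\geq0$ attains its maximum, and that for all reflections
\begin{equation}\label{principle}
\Phi(a)^2\leq\Phi(a^+)\Phi(a^-).
\end{equation}
Then $\Phi$ has a constant maximizer. Indeed, take a maximizer with the fewest edges $xy$ such that $a_x\neq a_y$. If there were such an edge, reflection through it would give two maximizers $a^\pm$, one of which has fewer such edges.

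\begin{lemma}\label{lem:RP}
\begin{enumerate}
\item[(a)] For every $D\subset\T$ we have $\langle\sigma_D\rangle\leq1$.
\item[(b)] If $D\subset\T_-$, and the real function $f$ depends only on the dimers inside $\T_+$, then $\bigl|\int f\,d\PP^D\bigr|^2\leq\int f^2\,d\PP_{L,m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{RP}, $\langle\sigma_D\rangle$ satisfies \eqref{principle} as a function of the indicator of $D$. Its values at $D=\emptyset$ and $D=\T$ are $1$ and $1/Z_m(\T)\leq1$. This proves (a).

For (b), write $f$ as a multi-affine polynomial in the edge indicators, and let $F$ be obtained by substituting $\sigma_x\sigma_y$ for the indicator of $xy$. Then $\int f\,d\PP^D=\langle F\sigma_D\rangle$, and
\[
\langle F\theta F\rangle=\int f\cdot(f\circ\theta)\,d\PP_{L,m}\leq\int f^2\,d\PP_{L,m}.
\]
Now apply \eqref{RP} and (a).
\end{proof}

For $k$ in the dual torus put $\widehat G(k)=\sum_xG(x)e^{-ik\cdot x}$ and $\gamma(k)=\frac1d\sum_j\cos k_j$, and let $\hat\pi=(\pi,\dots,\pi)$. Without the factor $1-2p$, the next estimate is the infrared bound of \cite{SS}. We gain this factor by using rotations in place of Gaussian shifts.

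\begin{lemma}\label{lem:IR}
For $m\geq0$ and $k\neq0,\hat\pi$,
\begin{equation}\label{IR}
-\frac{1-2p}{2d(1+\gamma(k))}\leq\widehat G(k)\leq\frac{1-2p}{2d(1-\gamma(k))}.
\end{equation}
\end{lemma}

\begin{proof}
Let either $\phi_x=\sigma_x$ for all $x$, or $\phi_x=i\eps(x)\sigma_x$ for all $x$. In both cases $\theta\phi_x=\phi_{\theta x}$, and $\phi_x\phi_y=\sigma_x\sigma_y$ for neighbors. For $a\in\mathbb R^\T$ define
\[
u_x=(\cos a_x-\phi_x\sin a_x,\ \sin a_x+\phi_x\cos a_x),\qquad
\mathcal Z(a)=\Bigl[e^{m\sum_x\sigma_x}\prod_{xy}u_x\cdot u_y\Bigr].
\]
Expand the scalar products on the edges between $\T_+$ and $\T_-$. Then \eqref{factor} and the Cauchy--Schwarz inequality show that $|\mathcal Z|$ satisfies \eqref{principle}. It is continuous and periodic, and equals $Z_m(\T)$ on constants. Therefore $|\mathcal Z(a)|\leq Z_m(\T)$.

For small $a$, and with $\tau=\tan(a_x-a_y)$, we have
\begin{align*}
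u_x\cdot u_y&=\cos(a_x-a_y)\bigl(1+\tau(\phi_y-\phi_x)+\phi_x\phi_y\bigr)\\
&=\cos(a_x-a_y)\,(1+\sigma_x\sigma_y)\exp\bigl(\tau(\phi_y-\phi_x)+\tau^2\sigma_x\sigma_y\bigr).
\end{align*}
Expanding the inequality ${\rm Re}\,(\mathcal Z(ta)+\mathcal Z(-ta))\leq2Z_m(\T)$ to second order in $t$ gives
\begin{equation}\label{second}
\Bigl\langle\Bigl(\sum_x\phi_x(\Delta a)_x\Bigr)^2\Bigr\rangle\leq(1-2p)\sum_{xy}(a_x-a_y)^2,
\end{equation}
where $\Delta$ is the graph Laplacian. For our two choices, $\langle\phi_x\phi_y\rangle$ equals $G(x-y)$ and $-\eps(x-y)G(x-y)$, respectively. The symbol of $-\Delta$ is $2d(1-\gamma)$, and $\gamma(k+\hat\pi)=-\gamma(k)$. So the two choices give the two inequalities in \eqref{IR}.
\end{proof}

We also need the path identity of Heilmann and Lieb \cite{HL},
\begin{equation}\label{HL}
W(x):=\eps(x)\bigl(s^2-G(x)\bigr)=\sum_{P:\,0\to x}\langle\sigma_P\rangle^2 .
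\end{equation}
The sum is over self-avoiding paths, and $\sigma_P$ is the product over all sites of $P$. For $x=0$ the identity is trivial. For $x\ne0$, compare pairs of matchings of $(\T,\T\setminus\{0,x\})$ with pairs of matchings of $(\T\setminus\{0\},\T\setminus\{x\})$. Exchanging the matchings along the alternating path from $0$ is a weight preserving bijection, except for the pairs in which this path ends at $x$. These give the right hand side.

In a matching of $\T\setminus\{0\}$, the unmatched odd sites outnumber the unmatched even sites by one. Thus $m\sum_x\eps(x)G(x)=-s$, so that $\sum_xW(x)=s/m$ for $m>0$. Since $W\geq0$ and $s\leq1$, we obtain
\begin{equation}\label{Ward}
0\leq\overline G-s^2\leq\frac2{mn}.
\end{equation}

\begin{lemma}\label{lem:limit}
Consider a sequence of pairs $(L,m)$ with $L\to\infty$, along which $G$ converges pointwise to a function $G_\infty$ on $\Z^d$. Then $\overline G$ converges, and
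\[
\lim\overline G=\lim_{x\to\infty,\ x\ {\rm odd}}G_\infty(x).
\]
If $m=0$ along the sequence, then this limit is at least $1/(40d)$.
\end{lemma}

\begin{proof}
For odd $x$, Fourier inversion reads
\begin{equation}\label{inversion}
G(x)=\overline G+\frac1n\sum_{k\neq0,\hat\pi}\widehat G(k)e^{ik\cdot x}.
\end{equation}
By \eqref{IR} we have $|\widehat G|\leq(1-|\gamma|)^{-1}$. This function has inverse square singularities at $0$ and $\hat\pi$, so its Riemann sums converge for $d\geq3$. Hence the signed measures $\frac1n\sum_{k\neq0,\hat\pi}\widehat G(k)\delta_k$ are bounded, and all their limit points are absolutely continuous. The first claim follows from the Riemann--Lebesgue lemma.

Let $m=0$. Average \eqref{inversion} over the neighbors of $0$ and use \eqref{IR}. With normalized Lebesgue measure on $[-\pi,\pi]^d$, this gives
\[
2d\lim\overline G\geq1-\Bigl(1-\frac1d\Bigr)K_d,\qquad K_d=\int\frac{|\gamma|}{1-|\gamma|}=\int\frac{\gamma^2+|\gamma|}{1-\gamma^2}.
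\]
The integral $R_d=\int\gamma^2/(1-\gamma^2)$ is the expected number of returns of simple random walk. By the Cauchy--Schwarz inequality, $K_d\leq R_d+\sqrt{R_d(1+R_d)}$. The classical values $R_3=0.516\ldots$ and $R_4=0.239\ldots$ \cite[Section 5.9]{Finch} give $K_3<1.41$ and $K_4<0.81$. By Jensen's inequality $K_d$ is nonincreasing in $d$. So $(1-1/d)K_d<0.95$ for all $d\geq3$.
\end{proof}

\section{Behavior of alternating paths}\label{sec:paths}

We encode a matching $M$ by the field $M_x\in\{0,\pm e_1,\dots,\pm e_d\}$ that points from $x$ to its partner, with $M_x=0$ if $x$ is unmatched. Shannon entropy is denoted by $\Ent$. For a stationary field $R=(R_x)_{x\in\Z^d}$ with finitely many values, and a $\sigma$-field $\mathcal A$ that is mapped to itself by translations, put
\[
\ent(R\mid\mathcal A)=\lim_\Lambda|\Lambda|^{-1}\Ent(R_\Lambda\mid\mathcal A).
\]
Limits in $\Lambda$ are along cubes of increasing side. Let $\mathcal N(\Lambda)$ be the number of patterns $M_\Lambda$ that occur in perfect matchings of $\Z^d$, and let $h=\lim|\Lambda|^{-1}\log\mathcal N(\Lambda)$. A stationary perfect matching has $\ent(M)\leq h$. We call its law \emph{maximal} if equality holds.

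If $\Lambda$ is a cube with $L^d$ sites and $X\subset\Lambda$, then
\begin{equation}\label{count}
Z_0(X)\leq Z_0(\T_L)\leq\mathcal N(\Lambda)\leq e^{CL^{d-1}}Z_0(\T_L).
\end{equation}
The first inequality follows from Lemma \ref{lem:RP}(a), and the second by periodic extension. The third follows from the first after fixing the dimers that leave $\Lambda$.

\begin{lemma}\label{lem:maximal}
Every local limit point of $\PP_{L,m}$, as $L\to\infty$ and $m\to0$, is maximal. It gives probability $1/(2d)$ to each edge.
\end{lemma}

\begin{proof}
A site is unmatched with probability $ms\leq m$. So the limit is carried by perfect matchings, and it inherits the symmetries of the torus. For $m\leq1$, no matching has probability above $1/Z_0(\T)$. By \eqref{count}, the entropy of $\PP_{L,m}$ is therefore at least $(h-o(1))n$. By subadditivity, its marginal on a fixed cube $Q$ has entropy at least $(h-o(1))|Q|$. This bound passes to the limit.
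\end{proof}

Given a matching and a cube $Q$, let $Q'$ be the set of sites of $Q$ that are not matched to a site outside $Q$. Let $P$ be a self-avoiding path with an odd number of edges, and let $P_{\rm odd}$ consist of its first, third, \dots, last edge. For a law $\lambda$ on matchings and sites $u,v$ we define
\[
\lambda[P]=\lambda(P_{\rm odd}\subset M),\qquad A_\lambda(u,v)=\sum_{P:\,u\to v}\lambda[P]^2,
\]
with $A_\lambda(u,v)=0$ if $u-v$ is even. On the torus, \eqref{HL} says that
\begin{equation}\label{Atorus}
A_{\PP_{L,m}}(0,x)=G(x)-s^2\leq1\qquad\text{for odd }x.
\end{equation}

Part (a) of the next lemma is a conditional form of a standard fact, cf.\ \cite{BS}. Part (b) transfers the bound in \eqref{Atorus} to all maximal laws, whether or not they are limits of measures on tori.

\begin{lemma}\label{lem:gibbs}
Let $M$ have a maximal law $\lambda$.
\begin{enumerate}
\item[(a)] Suppose that $\ent(M\mid\mathcal A)=h$, and let $Q$ be a cube. Conditionally on $\mathcal A$ and $Q'$, the restriction of $M$ to $Q'$ is a uniform perfect matching of $Q'$.
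\item[(b)] $A_\lambda(u,v)\leq1$ for all $u,v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tile a large cube $\Lambda$ of even side $L$ by translates $Q^1,\dots,Q^N$ of $Q$. Let $\partial$ be the set of dimers that meet $\Lambda$ and are not contained in a single tile. It determines the sets $(Q^i)'$.

(a) Resampling each $(Q^i)'$ uniformly produces another perfect matching of $\Z^d$. Hence
\[
\log\mathcal N(\Lambda)\geq\Ent(\partial)+N\,\E\log Z_0(Q').
\]
On the other hand,
\[
\Ent(M_\Lambda\mid\mathcal A)\leq\Ent(\partial)+N\Ent(M_{Q'}\mid Q',\mathcal A).
\]
Both left hand sides are $(h+o(1))|\Lambda|$. It follows that $\Ent(M_{Q'}\mid Q',\mathcal A)\geq\E\log Z_0(Q')$. This is possible only for the uniform distribution.

(b) Let $u-v$ be odd, let $Q$ contain $D=\{u,v\}$ and all its neighbors, and put $\rho=Z_0(Q'\setminus D)/Z_0(Q')$. Define $D_i$ and $\rho_i$ in the tile $Q^i$ by translation. For $I\subset\{1,\dots,N\}$, the sum of $\prod_{i\in I}\rho_i$ over all patterns $M_\Lambda$ equals
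\[
\sum_\partial\prod_{i\in I}Z_0\bigl((Q^i)'\setminus D_i\bigr)\prod_{i\notin I}Z_0\bigl((Q^i)'\bigr).
\]
This counts distinct matchings whose set of unmatched sites in $\Lambda$ is $\bigcup_{i\in I}D_i$. After fixing the dimers that leave $\Lambda$, we see from \eqref{count} that it is at most $e^{CL^{d-1}}\mathcal N(\Lambda)$. For $t>0$, Jensen's inequality now gives
\begin{align*}
\Ent(M_\Lambda)+N\,\E\log(1+t\rho)&\leq\log\sum_{M_\Lambda}\prod_{i=1}^N(1+t\rho_i)\\
&\leq N\log(1+t)+\log\mathcal N(\Lambda)+CL^{d-1}.
\end{align*}
Letting $L\to\infty$ we get $\E\log(1+t\rho)\leq\log(1+t)$. Letting $t\downarrow0$ we get $\E\rho\leq1$.

Fix a perfect matching $M^*$ of $\Z^d$. Consider the paths $P$ from $u$ to $v$ in the interior of $Q$ with $P_{\rm odd}\subset M^*$. If $M_0$ is a perfect matching of $Q'$ containing $P_{\rm odd}$, then the symmetric difference $M_0\triangle P$ is a perfect matching of $Q'\setminus D$. The map $(M_0,P)\mapsto M_0\triangle P$ is injective, since $P$ is recovered by starting at $u$ and following $M^*$ and $M_0\triangle P$ alternately. By (a) with trivial $\mathcal A$, the sum of $\lambda[P]$ over these paths is at most $\E\rho\leq1$. Average over $M^*$ with law $\lambda$, and let $Q$ increase to $\Z^d$.
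\end{proof}

For two matchings $M^1,M^2$ we write $u\leftrightarrow v$ if $u$ and $v$ lie in the same component of $M^1\cup M^2$.

\begin{theorem}\label{thm:sparse}
There is a maximal law $\mu$ that is mixing, gives probability $1/(2d)$ to each edge, and satisfies
\begin{equation}\label{sparse}
\lim_{x\to\infty}(\mu\otimes\lambda)(0\leftrightarrow x)=0
\end{equation}
for every maximal law $\lambda$.
\end{theorem}

\begin{proof}
Choose a sequence with $m\to0$ and $mn\to\infty$ along which $\PP_{L,m}$ converges locally, say to $\mu$, and $G$ converges pointwise. Lemma \ref{lem:maximal} applies to $\mu$. By \eqref{Ward}, \eqref{Atorus} and Lemma \ref{lem:limit}, the functions $A_{\PP_{L,m}}(0,\cdot)$ converge pointwise to a function $w$ with $w(x)\to0$ as $x\to\infty$. By Fatou's lemma, $A_\mu(0,x)\leq w(x)$.

Let $M^1,M^2$ be independent matchings of $\Z^d$ or of the torus, with laws $\lambda_1,\lambda_2$, and assume $A_{\lambda_2}\leq1$. Suppose that $u\leftrightarrow v$, where $u$ and $v$ are at distance at least $5$. Remove at most one edge from each end of an alternating path between them. We obtain a path $P$ from $u'$ to $v'$, with $|u-u'|,|v-v'|\leq1$, whose first and last edges are in $M^1$. Let $P^\circ$ be $P$ without its two end sites. Then $P_{\rm odd}\subset M^1$ and $P^\circ_{\rm odd}\subset M^2$. For given $u',v'$ there are at most $(2d)^2$ choices for the ends of $P^\circ$, so
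\[
\sum_{P:\,u'\to v'}\lambda_1[P]\lambda_2[P^\circ]\leq A_{\lambda_1}(u',v')^{1/2}\Bigl(\sum_{P:\,u'\to v'}\lambda_2[P^\circ]^2\Bigr)^{1/2}\leq2d\,A_{\lambda_1}(u',v')^{1/2}.
\]
Consequently
\begin{equation}\label{CS}
(\lambda_1\otimes\lambda_2)(u\leftrightarrow v)\leq C\max_{|u-u'|,|v-v'|\leq1}A_{\lambda_1}(u',v')^{1/2}.
\end{equation}
Together with Lemma \ref{lem:gibbs}(b), this proves \eqref{sparse}.

To prove mixing, let $f$ and $g$ depend on finitely many sites, and let $M^1,M^2$ be independent with law $\PP_{L,m}$. Twice the covariance of $f$ and $g$ is the mean of $(f(M^1)-f(M^2))(g(M^1)-g(M^2))$. Exchange $M^1$ and $M^2$ on all components that meet the support of $f$. This preserves the measure and changes the sign of the first factor. It leaves the second factor unchanged unless the two supports are connected. So the covariance is bounded by a constant times the probability of such a connection. Apply \eqref{CS}, pass to the limit along our sequence, and translate $g$ to infinity.
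\end{proof}

\section{Proof of Theorems \ref{thm:bessel}--\ref{thm:monomer}}\label{sec:proofs}

From now on $\mu$ is the law of Theorem \ref{thm:sparse}. We need two more lemmas. The first says that a matching with small mean current can be rearranged near the origin.

Let $Q_\ell=[-\ell,\ell]^d\cap\Z^d$. The current of a matching $M$ from $x$ to $x+e_j$ is
\[
v_j(x)=\eps(x)\Bigl(\mathbf 1\{M_x=e_j\}-\frac1{2d}\Bigr).
\]
It has zero divergence at every matched site. For integers $r,\ell\geq1$ put
\[
\bar v_r(x)=\frac1{|Q_r|}\sum_{y\in x+Q_r}v(y),\qquad \mathcal J_{r,\ell}(M)=\frac1{\ell^d}\sum_{x\in Q_\ell}|\bar v_r(x)|.
\]
Under $\mu$ the current has mean zero, and its covariances tend to zero. Hence
\begin{equation}\label{eta}
\eta(r):=\bigl(\E_\mu|\bar v_r(0)|^2\bigr)^{1/2}\longrightarrow0\qquad\text{as }r\to\infty .
\end{equation}

\begin{lemma}\label{lem:hall}
For every integer $b\geq1$ there is $\delta>0$ with the following property. Let $\ell\geq r/\delta$, and let $M$ be a matching that covers $Q_\ell\setminus Q_b$. Suppose that $\mathcal J_{r,\ell}(M)\leq\delta$, and that $Q_\ell'$ has equally many even and odd sites. Then every edge $e$ at the origin belongs to a perfect matching of $Q_\ell'$.
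\end{lemma}

\begin{proof}
Constants in this proof depend only on $b$ and $d$. We may assume that $\ell$ is large. Let $K$ be $Q'_\ell$ without the two ends of $e$, and suppose that $K$ has no perfect matching. By Hall's theorem, some set of even sites of $K$ has fewer neighbors in $K$ than elements. Let $S$ consist of this set and its neighbors in $K$, and let $S^*=K\setminus S$. Then $S$ has more even than odd sites, $S^*$ has more odd than even sites, and every edge between $S$ and $S^*$ has its odd end in $S$.

All sites of $K\setminus Q_{b+1}$ are matched by $M$ within $K$. So all but $C$ even sites of $S$ are matched to odd sites of $S$. Since the odd sites are fewer, at most $C$ dimers join $S$ to $S^*$. On every other edge from $S$ to $S^*$ the current is exactly $1/(2d)$.

We claim that $S$ meets each shell $B_t=Q_t\setminus Q_{t-1}$ with $b+1\leq t\leq\ell-1$. Otherwise $S$ splits into an outer and an inner part. The even sites of the outer part are matched to odd sites of the outer part. All lattice neighbors of the even sites of the inner part lie in the inner part, except possibly the odd end of $e$. A finite nonempty set of even sites has strictly more neighbors than elements. So neither part has more even than odd sites, which is a contradiction. By symmetry $S^*$ also meets each of these shells.

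Let $\beta(t)$ be the number of edges between $S$ and $S^*$ inside $Q_t$. Sum the divergence of $v$ over $S\cap Q_t$. The edges to $S^*\cap Q_t$ contribute $\beta(t)/(2d)+O(1)$, and those leaving $Q_t$ contribute $O(|S\cap B_t|)$. The total is $O(1)$. The same argument applies to $S^*$, so the claim gives
\begin{equation}\label{perimeter}
\beta(t)+1\leq C\min\bigl(|S\cap B_t|,|S^*\cap B_t|\bigr),\qquad b+1\leq t\leq\ell-1 .
\end{equation}
Put $F(t)=\min(|S\cap Q_t|,|S^*\cap Q_t|)\geq1$. The edge isoperimetric inequality in a cube gives $\beta(t)+1\geq cF(t)^{1-1/d}$. By \eqref{perimeter}, $F(t)-F(t-1)\geq cF(t)^{1-1/d}$, and so $F(t)^{1/d}-F(t-1)^{1/d}\geq c$. We conclude that
\begin{equation}\label{area}
\beta(\lfloor\ell/2\rfloor)\geq c\ell^{d-1},\qquad\beta(\ell-1)\leq C\ell^{d-1}.
\end{equation}

Fix a smooth function $\chi_0\geq0$ that equals $1$ on $[-\frac12,\frac12]^d$ and vanishes outside $[-\frac34,\frac34]^d$. Put $\chi(x)=\chi_0(x/\ell)$ and $\xi=\mathbf 1_S\nabla\chi$, where $\nabla$ is the forward difference gradient. We have $\sum_x\chi\mathbf 1_S\,{\rm div}\,v=O(1)$. Summation by parts gives
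\[
\frac{\beta(\lfloor\ell/2\rfloor)}{2d}\leq C+\sum_xv(x)\cdot\xi(x).
\]
By the upper bound in \eqref{area}, $\sum_x|\xi(x+e_j)-\xi(x)|\leq C\ell^{d-2}$. So replacing $v$ by $\bar v_r$ changes the last sum by at most $Cr\ell^{d-2}$. Since $|\xi|\leq C/\ell$, the lower bound in \eqref{area} yields
\[
c\leq C\bigl(\mathcal J_{r,\ell}(M)+r/\ell\bigr)\leq2C\delta .
\]
This is false for small $\delta$.
\end{proof}

The second lemma is a version of the principle that additivity of entropy implies independence over the Pinsker factor \cite{Berg}. We give a direct proof, which uses the random ordering of Kieffer \cite{Kieffer}. By a local factor of a field $X$ we mean a field $R$ such that $R_x$ is a fixed function of the restriction of $X$ to $x+Q_b$, for some $b$.

\begin{lemma}\label{lem:cond}
Let $X$ be a stationary field with finitely many values. On a stationary extension of the probability space there is a $\sigma$-field $\cT$, mapped to itself by translations, such that the following holds for all local factors $R,\widetilde R$ of $X$.
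\begin{enumerate}
\item[(a)] $\ent(R\mid\cT)=\ent(R)$.
\item[(b)] If $\ent(R,\widetilde R)=\ent(R)+\ent(\widetilde R)$, then the fields $R$ and $\widetilde R$ are conditionally independent given $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_x$ and $\tau_x$, $x\in\Z^d$, be uniform on $[0,1]$, independent of each other and of $X$. Define
\[
Y_k=\bigcup_{j\geq k}\ \bigcup_{x:\,\omega_x<2^{-j}}(x+Q_j).
\]
These random sets decrease, and their densities $\delta_k\leq\sum_{j\geq k}2^{-j}|Q_j|$ tend to zero. Let $\cF_k$ be generated by $\omega$ and the restriction of $X$ to $Y_k$, and let $\cT=\bigcap_k\cF_k$.

For $\mathcal A$ equal to $\cF_k$, to $\cT$, or to the trivial $\sigma$-field, put
\[
\varphi_t(R\mid\mathcal A)=\Ent\bigl(R_0\mid\mathcal A,\ \tau,\ (R_x:x\neq0,\ \tau_x<t)\bigr).
\]
This is nonincreasing in $t$. Apply the chain rule to $R_\Lambda$, with the sites ordered by $\tau$. Martingale convergence, for the sites far from the boundary of $\Lambda$, gives
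\begin{equation}\label{kieffer}
\ent(R\mid\mathcal A)=\int_0^1\varphi_t(R\mid\mathcal A)\,dt .
\end{equation}
The same computation shows that $|\Lambda|^{-1}\Ent(R_\Lambda\mid\omega,X_{Y_k\cap\Lambda})$ converges to $\ent(R\mid\cF_k)$. Since $\Ent(X_{Y_k\cap\Lambda}\mid\omega)\leq C\delta_k|\Lambda|$, we find
\[
\ent(R)\geq\ent(R\mid\cT)\geq\ent(R\mid\cF_k)\geq\ent(R)-C\delta_k .
\]
This proves (a).

By (a) and \eqref{kieffer}, $\varphi_t(R)=\varphi_t(R\mid\cT)\leq\Ent(R_0\mid\cT)$ for almost every $t$. Conversely, $\varphi_t(R)$ may be computed with $\omega$ in place of $\tau$. For large $k$ and $t\leq2^{-k}$ this shows that $\varphi_t(R)\geq\Ent(R_0\mid\cF_k)$. By reverse martingale convergence,
\begin{equation}\label{zero}
\lim_{t\downarrow0}\varphi_t(R)=\Ent(R_0\mid\cT).
\end{equation}

We always have $\varphi_t(R,\widetilde R)\leq\varphi_t(R)+\varphi_t(\widetilde R)$. Under the hypothesis of (b), equality holds for almost every $t$, by \eqref{kieffer}. Then \eqref{zero} says that $R_0$ and $\widetilde R_0$ are conditionally independent given $\cT$. Replacing $R_x$ and $\widetilde R_x$ by the blocks $R_{x+Q_j}$ and $\widetilde R_{x+Q_j}$ changes none of the three entropy rates. So the conclusion extends to the whole fields.
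\end{proof}

We begin with the uniqueness theorem, on which the other two depend.

\begin{proof}[\bf Proof of Theorem \ref{thm:unique}]
By Lemma \ref{lem:maximal}, Theorem \ref{thm:sparse} and compactness, it suffices to show that every maximal law $\lambda$ equals $\mu$.

Let $(M^1,M^2)$ have law $\mu\otimes\lambda$. The components of $M^1\cup M^2$ are doubled edges, cycles and bi-infinite paths. On each component, independently and with probability $1/2$, exchange the two matchings. Call the result $(M^3,M^4)$. The four matchings form a stationary field $X$, and as multisets of edges
\begin{equation}\label{union}
U:=M^1+M^2=M^3+M^4 .
\end{equation}
Let $\cT$ be the $\sigma$-field that Lemma \ref{lem:cond} associates with $X$, and let $\pi_i$ be the conditional law of $M^i$ given $\cT$.

\smallskip
\emph{Step 1: both pairs are conditionally independent.}
Let $\Lambda$ be a cube of side $L$, and let $\kappa$ be the number of cycles of $U$ of length at least four that are contained in $\Lambda$. Given $U_\Lambda$, the pair $(M^1,M^2)_\Lambda$ takes at most $2^{\kappa+CL^{d-1}}$ values. On the other hand, $(M^3,M^4)_\Lambda$ reveals $\kappa$ independent fair coins. Therefore
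\[
\ent(M^3,M^4)\geq\ent(M^1,M^2)=2h .
\]
Each of $M^3$ and $M^4$ has entropy at most $h$, so entropy is additive for both pairs. By Lemma \ref{lem:cond}(b), given $\cT$, the pair $(M^1,M^2)$ has law $\pi_1\otimes\pi_2$ and the pair $(M^3,M^4)$ has law $\pi_3\otimes\pi_4$.

\smallskip
\emph{Step 2: almost surely, $\pi_1$ gives positive probability to every edge.}
Let $e$ be an edge at the origin, and define $Q'_\ell$ from $M^1$. We have $\E\,\mathcal J_{r,\ell}(M^1)\leq C\eta(r)$. By \eqref{eta} and Lemma \ref{lem:hall}, with probability tending to one as $\ell\to\infty$, some perfect matching of $Q'_\ell$ contains $e$.

By Lemma \ref{lem:cond}(a), we may apply Lemma \ref{lem:gibbs}(a) with $\mathcal A=\cT$. It shows that on the event $\{\pi_1(e\in M)=0\}\in\cT$ there is almost surely no such matching, for any $\ell$. So this event has probability zero. Stationarity gives the claim for all edges.

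\smallskip
\emph{Step 3: almost surely, $(\pi_3,\pi_4)$ equals $(\pi_1,\pi_2)$ or $(\pi_2,\pi_1)$.}
Let $\mathcal E$ be the set of edges of a cube. Consider the polynomials
\[
g_i(z)=\int\prod_{e\in M\cap\mathcal E}z_e\ d\pi_i(M),\qquad z=(z_e)_{e\in\mathcal E}.
\]
They have degree at most one in each variable, and $g_i(1,\dots,1)=1$. By \eqref{union} and Step 1,
\[
g_1g_2=g_3g_4 .
\]
By Step 2, $g_1$ has degree exactly one in each variable. We claim that it is irreducible. A nontrivial factorization $g_1=qq^*$ would divide the variables between $q$ and $q^*$. Since the cube is connected, there would be two edges $e,e^*$ with a common site such that $q$ depends on $z_e$ and $q^*$ depends on $z_{e^*}$. Then $\partial_e\partial_{e^*}g_1=\partial_eq\,\partial_{e^*}q^*\neq0$. This is impossible, because no matching contains both edges.

Hence $g_1$ divides $g_3$ or $g_4$. The quotient has degree zero in every variable, so it equals $1$. Thus $(g_3,g_4)$ is $(g_1,g_2)$ or $(g_2,g_1)$. One of these two alternatives holds for infinitely many of the cubes $Q_\ell$, and then it holds for the measures themselves.

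\smallskip
\emph{Step 4: conclusion.}
Let $f$ be a real local function, let $f_x$ be its translate by $x$, and put $f_\Lambda=|\Lambda|^{-1}\sum_{x\in\Lambda}f_x$. By stationarity and Step 3,
\begin{align}
|\mu(f)-\lambda(f)|&\leq\E|\pi_1(f_\Lambda)-\pi_2(f_\Lambda)|=\E|\pi_3(f_\Lambda)-\pi_4(f_\Lambda)|\nonumber\\
&\leq\E|f_\Lambda(M^3)-f_\Lambda(M^4)|.\label{last}
\end{align}
Given $(M^1,M^2)$, the variables $\Xi_x=f_x(M^3)-f_x(M^4)$ have mean zero. Moreover $\Xi_x$ and $\Xi_y$ are conditionally independent, unless a component meets the supports of both $f_x$ and $f_y$. By \eqref{sparse}, $\E\,\Xi_x\Xi_y\to0$ as $x-y\to\infty$. So the right hand side of \eqref{last} tends to zero as $\Lambda$ increases, and $\lambda=\mu$.
\end{proof}

A monomer correlation is not in general the probability of a local event. To deduce its convergence, we show that the monomers can nearly always be removed by a local rearrangement.

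\begin{proof}[\bf Proof of Theorem \ref{thm:monomer}]
Choose $b$ with $D\subset Q_b$, and let $\delta$ be as in Lemma \ref{lem:hall}. Fix $r$ and $\ell>\max(b,r/\delta)$. Until further notice, limits are taken along an arbitrary sequence with $L\to\infty$ and $m\to0$. We split the total mass $\langle\sigma_D\rangle$ of $\PP^D$ according to whether $Q'_\ell$ has a perfect matching.

If $D\subset X\subset Q_\ell$ and $Z_0(X)>0$, then
\[
\PP^D(Q'_\ell=X)=\PP_{L,m}(Q'_\ell=X)\,\frac{Z_m(X\setminus D)}{Z_m(X)} .
\]
So Theorem \ref{thm:unique} gives
\begin{equation}\label{good}
\PP^D\bigl(Z_0(Q'_\ell)>0\bigr)\longrightarrow c_\ell:=\E_\mu\frac{Z_0(Q'_\ell\setminus D)}{Z_0(Q'_\ell)} .
\end{equation}

By Lemma \ref{lem:RP}(a), the matchings with an unmatched site in $Q_\ell\setminus D$ have $\PP^D$-mass at most $m|Q_\ell|$, which tends to zero. For all other matchings, $Q_\ell'$ has equally many even and odd sites, and Lemma \ref{lem:hall} applies. Hence
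\[
\limsup\PP^D\bigl(Z_0(Q'_\ell)=0\bigr)\leq\frac1\delta\limsup\int\mathcal J_{r,\ell}\,d\PP^D .
\]
Let $x\in Q_\ell\setminus Q_{b+r+1}$. For large $L$, some reflection separates $D$ from the edges on which $\bar v_r(x)$ depends. Lemma \ref{lem:RP}(b) and Theorem \ref{thm:unique} then give $\limsup\int|\bar v_r(x)|\,d\PP^D\leq\eta(r)$. For the remaining $x$ the integral is at most $\sqrt d$. Combining this with \eqref{good}, we obtain
\[
c_\ell\leq\liminf\langle\sigma_D\rangle\leq\limsup\langle\sigma_D\rangle\leq c_\ell+\frac C\delta\Bigl(\eta(r)+\Bigl(\frac{b+r}\ell\Bigr)^d\Bigr).
\]
Now let $\ell\to\infty$, and then $r\to\infty$. By \eqref{eta}, $\langle\sigma_D\rangle$ converges to $\mathcal C(D)=\lim_{\ell\to\infty}c_\ell$, which does not depend on the sequence.

In particular, $G(x)\to\mathcal C(\{0,x\})$ for odd $x$. Every sequence has a subsequence along which $G$ also converges at the even sites. By Lemma \ref{lem:limit}, the first limit in \eqref{Sigma} exists. We use it to define $\Sigma\geq0$, and the same lemma gives
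\begin{equation}\label{constant}
\overline G\longrightarrow\Sigma^2\qquad\text{whenever }L\to\infty\text{ and }m\to0 .
\end{equation}
Taking $m=0$ shows that $\Sigma^2\geq1/(40d)$. The second formula in \eqref{Sigma} follows from \eqref{constant} and \eqref{Ward}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:bessel}]
Write $Z(m)=Z_m(\T)=\sum_kN_km^{2k}$. Here $N_k$ counts the matchings that leave $k$ even and $k$ odd sites unmatched. Marking one unmatched site of each parity gives
\[
\sum_{x\ {\rm even}}\ \sum_{y\ {\rm odd}}Z_m(\T\setminus\{x,y\})=\sum_kk^2N_km^{2k-2}.
\]
Equivalently, with the dependence of $\overline G$ on $m$ made explicit,
\[
Z''(m)+\frac1mZ'(m)=n^2\,\overline G(m)\,Z(m).
\]
Therefore the even polynomial $F_L(t)=Z(t/n)/Z(0)$ satisfies
\[
F_L(t)=1+\int_0^tu\log(t/u)\,\overline G(u/n)\,F_L(u)\,du,\qquad t\geq0 .
\]
If $\overline G$ is replaced by a constant $a^2$, the solution of this Volterra equation is $I_0(at)$. The kernel is nonnegative, so iteration shows that the solution is monotone in $\overline G$. By \eqref{constant}, $\overline G(u/n)\to\Sigma^2$ uniformly for bounded $u\geq0$. Hence $F_L(t)\to I_0(\Sigma t)$ for $t\geq0$.

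The coefficients of $F_L$ are nonnegative, so $|F_L(z)|\leq F_L(|z|)$ for complex $z$. By Vitali's theorem,
\begin{equation}\label{Psi}
\Psi_L(w):=\sum_k\frac{N_k}{N_0}\Bigl(\frac2{\Sigma n}\Bigr)^{2k}w^k\longrightarrow\Psi(w):=\sum_{k\geq0}\frac{w^k}{(k!)^2}
\end{equation}
locally uniformly on $\mathbb C$, together with all derivatives.

A matching counted by $N_k$ avoids the $\nu$ deleted sites with probability $\binom k\nu/\binom{n/2}\nu$. Applying \eqref{matching} to the remaining graph, we find that the ratio in \eqref{main} equals
\[
\sum_{k\geq\nu}(-1)^k\frac{N_k}{N_0}\frac{\binom k\nu}{\binom{n/2}\nu}\Bigl(\frac\zeta{\Sigma n}\Bigr)^{2k-\nu}
=\frac{(n/2)^\nu}{\nu!\binom{n/2}\nu}\,(-\Sigma)^\nu\Bigl(\frac\zeta2\Bigr)^\nu\Psi_L^{(\nu)}\Bigl(-\frac{\zeta^2}4\Bigr).
\]
The first factor on the right tends to $1$. Since $(\zeta/2)^\nu\Psi^{(\nu)}(-\zeta^2/4)=J_\nu(\zeta)$, the theorem follows from \eqref{Psi}.
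\end{proof}

\end{document}
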